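\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Comment}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\W}{\mathsf W}
\newcommand{\II}{\mathcal I}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\bX}{\mathbf X}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\law}{\operatorname{law}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Optimal Gaussian couplings in the sup norm]{Optimal Gaussian Couplings in the Sup Norm\\ for Sums of High-Dimensional Random Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
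Gaussian couplings in the sup norm are a basic tool for inference on many parameters at once. We determine their optimal accuracy. A normalized sum of $n$ independent centered vectors in $[-1,1]^p$ can be coupled with a Gaussian vector of the same covariance so that the expected maximal error over the coordinates is at most $C\sqrt{\log(1+p/n)}$. The constant is absolute, the covariance is arbitrary, and the order is best possible for every $n$ and $p$. In particular, the error is of order $\sqrt{p/n}$ for $p\le n$, with no logarithmic factor, and $p=o(n)$ is the exact condition for a vanishing worst-case error. Earlier bounds for this class require $p^2=o(n)$.

The result is a counterpart, for couplings, of Spencer's theorem in discrepancy theory. We derive it from a general inequality for unbounded summands, which also gives the optimal rate $(p/n)^{1/2-1/q}$ when their sup norms have $q>2$ moments. For bounded data, the nonparametric and multiplier bootstraps are shown to be as accurate as the Gaussian approximation.
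\end{abstract}

\maketitle

\section{Introduction}

A Gaussian coupling replaces a sum of independent random vectors by a Gaussian vector that is defined on the same probability space and is close to the sum. It takes the place of a limit distribution when the dimension grows with the sample size. For example, let $Z_1,\dots,Z_n$ be independent observations, let $f_1,\dots,f_p$ be bounded functions, and consider the normalized sample moments
$$
\frac1{\sqrt n}\sum_{i=1}^n\Big(f_k(Z_i)-E[f_k(Z_i)]\Big),\qquad k=1,\dots,p.
$$
If all of them are simultaneously within $o_P(1)$ of jointly Gaussian variables, then order statistics, ranges, minimax values and all other statistics that are Lipschitz in the sup norm can be studied as if the data were Gaussian. Couplings of this kind are also the finite-dimensional step in strong approximations of empirical processes (Dudley and Philipp \cite{DP}). The basic questions are how large $p$ may be, and how small the error can be made.

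This paper answers both questions. Let $X_1,\dots,X_n$ be independent centered vectors in $[-1,1]^p$. We show that there is a centered Gaussian vector $G$ with the covariance of $n^{-1/2}\sum_iX_i$ such that
\begin{equation}\label{eq:intro}
E\Big\|\frac1{\sqrt n}\sum_{i=1}^nX_i-G\Big\|_\infty\le C\sqrt{\log\Big(1+\frac pn\Big)}\le C\sqrt{\frac pn},
\end{equation}
where $C$ is an absolute constant. Nothing is assumed about the covariance, and the summands may be discrete and need not be identically distributed.

Our results fall into two groups. The first concerns the coupling itself. Theorem \ref{thm:main} bounds the error in terms of the tails of $\|X_i\|_\infty$, and Theorem \ref{thm:lower} shows that the bound is attained. Together they give the exact order of the worst-case error for all $n$ and $p$, both for bounded summands and under moment conditions. The second group concerns feasible approximations. Theorem \ref{thm:gauss} shows that replacing the covariance by its sample analog costs no more than the coupling bound, and Theorem \ref{thm:boot} extends \eqref{eq:intro} to the bootstrap.

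The classical result in this area is due to Yurinskii \cite{Y}; see Pollard \cite{Pollard}. The most recent versions for the sup norm are those of Cattaneo, Masini and Underwood \cite{CMU25,CMU26}. In the setting of \eqref{eq:intro} they give an error of order $(p^2\log^2(2p)/n)^{1/6}$ in probability, up to a slowly diverging factor, with improvements when higher moments are matched. A second line of work bounds the quadratic Wasserstein distance in the Euclidean norm. In our setting, Zhai \cite{Zhai} obtains $p\log n/\sqrt n$, and Eldan, Mikulincer and Zhai \cite{EMZ} obtain $p\sqrt{\log n/n}$. Fang, Su, Wang and Wang \cite{FSWW} obtain $p/\sqrt n$, which is optimal for that norm. Ruan \cite{Ruan} controls the mean square error of each coordinate under a single coupling, whereas \eqref{eq:intro} has the maximum inside the expectation. To our knowledge, all earlier sup-norm bounds that apply to every distribution on $[-1,1]^p$ need at least $p^2=o(n)$.

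The high-dimensional central limit theorems of Chernozhukov, Chetverikov and Kato \cite{CCK} and Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK} allow $p$ to be much larger than $n$. They approximate the law of the maximum or the probabilities of rectangles, and do not couple the whole vector. By Theorem \ref{thm:lower}, the whole vector cannot in general be coupled in that range.

The rate in \eqref{eq:intro} is familiar from discrepancy theory. Spencer \cite{Spencer} and Gluskin \cite{Gluskin} proved that any $n$ vectors in $[-1,1]^p$ can be given signs so that their sum has sup norm $O(\sqrt{n\log(1+p/n)})$. For $p=n$ this saves the factor $\sqrt{\log p}$ that a union bound would cost. Inequality \eqref{eq:intro} achieves the same saving when the laws of both vectors are prescribed. As in the constructive proofs of Spencer's theorem by Bansal \cite{Bansal}, Lovett and Meka \cite{LM}, and Pesenti and Vladu \cite{PV}, the reason is that a small set of coordinates can be protected at little cost. The potential in our Lemma \ref{lem:hess} plays the role of the regularizer in \cite{PV}.

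The proof rests on two new inequalities. One says that the Gaussian average of the Hessian of a Lipschitz function is a mixture of matrices whose columns are small, apart from a few. The other is a maximal inequality for quadratic forms indexed by such matrices. We combine them with several known devices, namely martingale embeddings as in \cite{EMZ}, Maurey's sampling method \cite{Pisier}, the log-determinant potential of Lai and Wei \cite{LW}, and the bound of Cohen et al.\ \cite{Cohen} on leverages relative to a random half of the data.

We bound the expected error, and do not study its tails or the process of partial sums. The couplings are obtained by duality, so the proof does not provide an algorithm for them. Our optimality statements concern the worst case over distributions, and particular distributions may admit better couplings.

{\bf Plan of the paper.} Section \ref{sec:frame} describes the framework. Section \ref{sec:main} states the coupling theorem, the lower bound and the two inequalities just mentioned. Section \ref{sec:boot} treats estimated covariances and the bootstrap. All proofs are in the Appendix.

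{\bf Notation.} A prime denotes transposition. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ for the Euclidean, $\ell_1$ and sup norms of a vector, and $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product of matrices. The vector of diagonal entries of $A$ is $\diag(A)$, and $e_1,e_2,\dots$ are the coordinate vectors. We use $\epsilon_1,\epsilon_2,\dots$ for uniform random signs and $g_1,g_2,\dots$ for $N(0,1)$ variables, independent of each other and of everything else. The letters $c$ and $C$ denote positive absolute constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. We set $0/0=0$.

\section{The Coupling Framework}\label{sec:frame}

\subsection{Setting}
We work under the following condition.

\medskip
\noindent\textbf{Condition I.} \textit{The random vectors $X_1,\dots,X_n$ in $\RR^p$ are independent, with $E[X_i]=0$ and $E\|X_i\|^2<\infty$ for all $i$.}
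\medskip

Put $S=\sum_iX_i$ and $\Sigma=\var(S)$. For integrable random vectors $U$ and $V$, or their laws, let
$$
\W(U,V)=\inf E\|U-V\|_\infty,
$$
where the infimum is over all couplings. It is attained, so a bound on $\W(S,N(0,\Sigma))$ yields a Gaussian vector close to $S$ on an extension of the original probability space.

Let $\LL$ be the class of smooth functions $F\colon\RR^p\to\RR$ that satisfy $\|\nabla F\|_1\le1$ and have bounded derivatives of every positive order. Kantorovich--Rubinstein duality (Villani \cite{Villani}, Chapter 5) and mollification give
\begin{equation}\label{eq:dual}
\W(U,V)=\sup_{F\in\LL}\big|E[F(U)]-E[F(V)]\big|.
\end{equation}
It follows that, if $Z$ is measurable with respect to a $\sigma$-field $\mathcal G$, then
\begin{equation}\label{eq:cond}
\W(Z+U,Z+V)\le E\Big[\W\big(\law(U|\mathcal G),\law(V|\mathcal G)\big)\Big].
\end{equation}
In particular, $\W$ is subadditive under convolution.

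\subsection{The Rate Functional}
Define $\psi(0)=0$ and
$$
\psi(v)=\sqrt{v\log(1+p/v)},\qquad v>0.
$$
Both $\psi^2$ and $\psi$ are increasing and concave. We have $\psi(v)\le\sqrt p$ for all $v$, with $\psi(v)\asymp\sqrt p$ for $v\ge p$, and $\psi(v)\asymp\sqrt{v\log(ep/v)}$ for $v\le p$. Moreover,
\begin{equation}\label{eq:psi}
\psi(2v)\le\sqrt2\,\psi(v),\qquad \psi^2(av)\le a\Big(1+\frac{\log(1/a)}{\log(1+p/v)}\Big)\psi^2(v)\quad\text{for }0<a\le1.
\end{equation}
For a finite family $X=(X_i)$ of random vectors in $\RR^p$, let
$$
\nu_X(t)=\sum_iP(\|X_i\|_\infty>t),\qquad \II(X)=\int_0^\infty\psi(\nu_X(t))\,dt.
$$
If there are $n$ vectors and $\|X_i\|_\infty\le b$ for all $i$, then $\II(X)\le b\psi(n)$. Since $\nu_X$ is nonincreasing,
\begin{equation}\label{eq:slice}
\sum_{j\in\mathbb Z}2^j\psi\big(\nu_X(2^{j-1})\big)\le4\,\II(X).
\end{equation}

\section{Coupling Theory for Sums of Independent Vectors}\label{sec:main}

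\subsection{Gaussian Coupling}
The following theorem is our main result. Inequality \eqref{eq:intro} is the special case in which $\|X_i\|_\infty\le1$.

\begin{theorem}[Gaussian Coupling in the Sup Norm]\label{thm:main}
Under Condition I,
$$
\W\big(S,N(0,\Sigma)\big)\le C\,\II(X).
$$
\end{theorem}

\subsection{Optimality}
The next theorem shows that the bound is attained. This remains true if the error is measured in probability.

\begin{theorem}[Lower Bound for All Couplings]\label{thm:lower}
Let $n,p\ge1$, $v\in[1,n]$ and $b>0$. There are i.i.d.\ symmetric vectors $X_1,\dots,X_n$ in $\RR^p$, with $\|X_i\|_\infty=b$ with probability $v/n$ and $X_i=0$ otherwise, such that every coupling of $S$ with $G\sim N(0,\Sigma)$ satisfies
$$
P\Big(\|S-G\|_\infty\ge c\,b\,\psi(v)\Big)\ge\frac12.
$$
For these vectors, $\II(X)=b\psi(v)$.
\end{theorem}

For $2<q<\infty$, let $\Delta_q(n,p)$ be the supremum of $\W(S/\sqrt n,N(0,\Sigma/n))$ over all families that satisfy Condition I and $n^{-1}\sum_iE\|X_i\|_\infty^q\le1$. Define $\Delta_\infty(n,p)$ in the same way, with the constraint $\max_i\|X_i\|_\infty\le1$.

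\begin{corollary}[Optimal Coupling Rates]\label{cor:rates}
For $2<q\le\infty$ and all $n,p\ge1$, up to factors depending only on $q$,
$$
\Delta_q(n,p)\asymp
\begin{cases}
(p/n)^{1/2-1/q}&\text{if }p\le n,\\
\sqrt{\log(ep/n)}&\text{if }p\ge n.
\end{cases}
$$
In particular, $\Delta_q(n,p)\to0$ if and only if $p/n\to0$.
\end{corollary}

\begin{remark}[Role of the covariance]
For bounded summands, a well-conditioned covariance does not improve the rate. If $v=n$, $b=1$ and $p\le n$ is a power of two, the vectors constructed for Theorem \ref{thm:lower} have coordinates $\pm1$ and identity covariance. The proof shows that even the root mean square of the $p$ coordinate errors of $S/\sqrt n$ is then at least $c\sqrt{p/n}$, with probability at least $1/2$. So in the worst case the largest error can be made as small, up to a constant, as the typical one. \qed
\end{remark}

\subsection{Two Auxiliary Inequalities}\label{sec:aux}
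Appending zero coordinates reduces Theorem \ref{thm:main} and the results of Section \ref{sec:boot} to the case where $p\ge2$ is a power of two, at the cost of a factor $\sqrt2$ in $\psi$. We assume this here and in their proofs. Let
$$
\KK=\{1,2,4,\dots,p\},\qquad L_K=\log(ep/K),\qquad \beta_K=\sqrt p\,(K/p)^{1/3}.
$$
Sums over $K$ run over $\KK$. For a symmetric $p\times p$ matrix $H$ with columns $H_k$ and a positive semidefinite matrix $\Omega$, define
\begin{equation}\label{eq:sK}
s_K^2(H,\Omega)=\min\Big\{\sum_{k=1}^p\frac{H_k'\Omega H_k}{\pi_k(1+K\pi_k)}\colon\ \pi_k\ge0,\ \sum_{k=1}^p\pi_k\le1\Big\}.
\end{equation}
Without the factor $1+K\pi_k$, this would be the squared sum of the column norms $(H_k'\Omega H_k)^{1/2}$. The factor discounts roughly the $K$ largest columns. The quantity $s_K^2$ is continuous in $(H,\Omega)$ and nonincreasing in $K$. As a function of $\Omega$, it is nondecreasing, concave and homogeneous of degree one.

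\begin{lemma}[Hessians of Lipschitz Functions]\label{lem:hess}
Let $F\in\LL$ and $G\sim N(0,\Omega)$. There is a bounded random symmetric matrix $H$ such that
$$
E[H]=E[\nabla^2F(G)]\quad\text{and}\quad E[s_K^2(H,\Omega)]\le64L_K\ \text{ for all }K\in\KK.
$$
\end{lemma}

\begin{lemma}[Maximal Inequality for Quadratic Forms]\label{lem:max}
Let $x_1,\dots,x_N\in[-1,1]^p$ and $\Sigma_x=\sum_ix_ix_i'$. There is a seminorm $\Xi$ on $\RR^N$, depending only on these vectors, with the following properties.

(i) $E[\Xi(a)^2]\le C$ for every random vector $a$ whose coordinates are independent, centered and bounded by one in absolute value.

(ii) For all $a\in\RR^N$, all $K_0\in\KK$ and all symmetric $H$, with $s_K=s_K(H,\Sigma_x)$,
$$
\Big|\sum_{i=1}^Na_i\,x_i'Hx_i\Big|\le\Xi(a)\sum_{K<K_0}\beta_Ks_K+C\,1\{K_0<p\}\min\Big\{\sqrt N\|a\|_\infty,\ \Big(\frac p{K_0}\Big)^{1/8}\|a\|\Big\}s_{K_0}.
$$
\end{lemma}

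We shall take $K_0=K(u)$, the smallest element of $\KK$ that is at least $pu$, for various $u\in(0,1]$. With this choice,
\begin{equation}\label{eq:Ku}
\sum_{K<K(u)}\beta_K\sqrt{L_K}\le C\sqrt p\,u^{1/4},\qquad L_{K(u)}\le\log\frac eu,\qquad \Big(\frac p{K(u)}\Big)^{1/8}\sqrt{L_{K(u)}}\le Cu^{-1/6}.
\end{equation}

\begin{remark}[How the logarithm is avoided]
Interpolating between two laws leads to expressions of the form $\sum_ia_ix_i'E[\nabla^2F(G)]x_i$ with centered random $a_i$. Lemma \ref{lem:hess} with $K=1$ bounds the sum of all column norms by $C\sqrt{\log(ep)}$, which is the price of a union bound. Lemma \ref{lem:max} uses the symmetry of $H$ to charge the few large columns at a lower rate. The logarithms then appear only in the geometrically convergent sum in \eqref{eq:Ku}. \qed
\end{remark}

\section{Estimated Covariances and Resampling Methods}\label{sec:boot}

In applications $\Sigma$ is unknown. The next theorem compares the Gaussian laws with the sample and population covariances. It is also a step in the proof of Theorem \ref{thm:main}.

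\begin{theorem}[Gaussian Coupling with Estimated Covariance]\label{thm:gauss}
Let $Y_1,\dots,Y_n$ be independent, not necessarily centered, random vectors in $\RR^p$ with $E\|Y_i\|^2<\infty$. Put $\hat\Omega=\sum_iY_iY_i'$ and $\Omega=E[\hat\Omega]$. Then
$$
E\Big[\W\big(N(0,\hat\Omega),N(0,\Omega)\big)\Big]\le C\,\II(Y).
$$
\end{theorem}

Let $\bar X=S/n$. The nonparametric bootstrap uses $S^*=\sum_i(X_i^*-\bar X)$, where $X_1^*,\dots,X_n^*$ are drawn from the data with replacement. The Gaussian and Rademacher multiplier bootstraps use $S^*=\sum_ig_i(X_i-\bar X)$ and $S^*=\sum_i\epsilon_i(X_i-\bar X)$.

\begin{theorem}[Bootstrap Couplings]\label{thm:boot}
Suppose that Condition I holds and that $\|X_i\|_\infty\le b$ for all $i$. For each of the three methods,
$$
E\Big[\W\Big(\law\big(S^*/\sqrt n\mid X_1,\dots,X_n\big),\ \law\big(S/\sqrt n\big)\Big)\Big]\le Cb\sqrt{\log(1+p/n)}.
$$
\end{theorem}

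\begin{remark}[Comparison with existing bootstrap couplings]
By \eqref{eq:dual}, the bootstrap is consistent simultaneously for all statistics that are $1$-Lipschitz in the sup norm as soon as $p=o(n)$. The general bootstrap coupling in \cite{CMU26} needs only fourth moments, but its rate is $\sqrt{p\log(2p)}/n^{1/4}$ for the nonparametric and third-order multiplier bootstraps, also for bounded data. That paper improves the power of $n$ to $1/3$ under further conditions, including one on the spectrum of the covariance. \qed
\end{remark}

\appendix

\section{Proofs for Section \ref{sec:main}}

The proof of Theorem \ref{thm:main} uses Theorem \ref{thm:gauss}, which is deduced from Lemmas \ref{lem:hess} and \ref{lem:max} in Appendix \ref{app:boot}. Those lemmas are proved in Appendices \ref{app:hess} and \ref{app:max}, without reference to the theorems.

\subsection{Sums with Random Signs}
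Define
$$
\rho(n)=\sup_{x_1,\dots,x_n\in[-1,1]^p}\W\Big(\sum_i\epsilon_ix_i,\sum_ig_ix_i\Big),\qquad \kappa=\sup_{n\ge1}\frac{\rho(n)}{\psi(n)}.
$$
The function $\rho$ is nondecreasing and $\rho(n)\le2n$. At this point $\kappa$ may depend on $p$.

\begin{lemma}[Reduction to Random Signs]\label{lem:reduce}
Under Condition I, $\W(S,N(0,\Sigma))\le C(1+\kappa)\II(X)$.
\end{lemma}

\begin{proof}
Let $(\tilde X_i)$ be an independent copy of $(X_i)$, and put $U=\sum_i(X_i+\tilde X_i)/2$ and $Y_i=(X_i-\tilde X_i)/2$. Then $S$ has the law of $U+\sum_i\epsilon_iY_i$, and $\hat\Omega=\sum_iY_iY_i'$ has mean $\Sigma/2$.

Condition on $(X,\tilde X)$, and let $n_j$ be the number of $i$ with $2^{j-1}<\|Y_i\|_\infty\le2^j$. Treating each of these groups separately, we see that the conditional law of $\sum_i\epsilon_iY_i$ is within $\kappa\sum_j2^j\psi(n_j)$ of $N(0,\hat\Omega)$. By the concavity of $\psi$ and \eqref{eq:slice}, the mean of this bound is at most $4\kappa\II(Y)$. Also, $\nu_Y\le2\nu_X$, so $\II(Y)\le\sqrt2\,\II(X)$. Theorem \ref{thm:gauss} and \eqref{eq:cond} now give $\W(S,U+G_1)\le C(1+\kappa)\II(X)$, where $G_1\sim N(0,\Sigma/2)$ is independent of $U$. Hence
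$$
\W\big(S,N(0,\Sigma)\big)\le C(1+\kappa)\II(X)+\W\big(U,N(0,\Sigma/2)\big).
$$
The vector $U$ has covariance $\Sigma/2$ and is a sum of $2n$ independent centered vectors with tail function $t\mapsto2\nu_X(2t)$. By \eqref{eq:psi}, their rate functional is at most $\II(X)/\sqrt2$. We may therefore iterate and sum a geometric series. The remainder after $j$ steps is at most $2(2^{-j}\tr\Sigma)^{1/2}$, which tends to zero.
\end{proof}

We next interpolate between signs and Gaussian variables. Let $\xi_1,\xi_2,\dots$ be independent standard Brownian motions stopped on reaching $\pm1$, so that the $\xi_i(\infty)$ are uniform signs. Put
$$
\chi(t)=P(|\xi_1(t)|<1),\qquad r(t)=\int_t^\infty\chi=1-E[\xi_1(t)^2],\qquad a_i(t)=1\{|\xi_i(t)|<1\}-\chi(t).
$$
The eigenfunction expansion for the exit time from $[-1,1]$ gives $\chi(t)\asymp r(t)\asymp e^{-\pi^2t/8}$.

Given $x_1,\dots,x_N\in[-1,1]^p$, let $G_x\sim N(0,\Sigma_x)$, and let $G_0$ be any centered Gaussian vector, possibly zero. Take $G_x$, $G_0$ and $(\xi_i)$ independent, and set
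$$
V_t=G_0+\sum_{i=1}^N\xi_i(t)x_i,\qquad Z_t=V_t+\sqrt{r(t)}\,G_x,\qquad \bar a(t)=E[a(t)\mid V_t],
$$
where $a(t)=(a_i(t))_{i\le N}$. Then $Z_0=G_0+G_x$, and $Z_t$ converges in mean to $Z_\infty=G_0+\sum_i\xi_i(\infty)x_i$.

\begin{lemma}[Interpolation]\label{lem:interp}
For all $F\in\LL$, $t>0$ and $u\in(0,1]$,
$$
\Big|\frac d{dt}E[F(Z_t)]\Big|\le\frac C{\sqrt{r(t)}}\Big(\sqrt p\,u^{1/4}+1\{u<1\}\min\Big\{\sqrt{N\log(e/u)},\ u^{-1/6}E\|\bar a(t)\|\Big\}\Big).
$$
\end{lemma}

\begin{proof}
The function $\phi(t,z)=E[F(z+\sqrt{r(t)}G_x)]$ satisfies $\partial_t\phi=-\chi(t)\langle\Sigma_x,\nabla^2\phi\rangle/2$. It\^o's formula and conditioning on $V_t$ give
$$
\frac d{dt}E[F(Z_t)]=\frac12E\Big[\sum_i\bar a_i(t)\,x_i'\nabla^2\phi(t,V_t)x_i\Big].
$$
For fixed $z$, apply Lemma \ref{lem:hess} to $F(z+\cdot)$ and $\Omega=r(t)\Sigma_x$. It shows that $\nabla^2\phi(t,z)=E[H]$, where $E[s_K(H,\Sigma_x)]\le8\sqrt{L_K/r(t)}$ for all $K$. Averaging Lemma \ref{lem:max}(ii) over $H$, with $K_0=K(u)$, and using \eqref{eq:Ku}, we obtain for all $z$ and $a$ that
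$$
\Big|\sum_ia_ix_i'\nabla^2\phi(t,z)x_i\Big|\le\frac C{\sqrt{r(t)}}\Big(\Xi(a)\sqrt p\,u^{1/4}+1\{u<1\}\min\Big\{\sqrt{N\log(e/u)}\|a\|_\infty,\ u^{-1/6}\|a\|\Big\}\Big).
$$
Take $z=V_t$ and $a=\bar a(t)$. We have $\|\bar a(t)\|_\infty\le1$, and $E[\Xi(\bar a(t))]\le E[\Xi(a(t))]\le C$ by Jensen's inequality and Lemma \ref{lem:max}(i).
\end{proof}

\begin{lemma}[Long Sums]\label{lem:long}
For all $n\ge8p$, $\rho(n)\le\rho(8p)+C\sqrt p$. In particular, $\kappa<\infty$.
\end{lemma}

\begin{proof}
Fix $x_1,\dots,x_n\in[-1,1]^p$ and put $\omega=8p/n\le1$.

\noindent{\bf Step 1} (Main argument). Step 2 provides a set $I$ of at least $n/5$ indices such that each $x_i$ with $i\in I$ has a representation
\begin{equation}\label{eq:rep}
x_i=\sum_{j\notin I}\gamma_jx_j,\qquad\|\gamma\|^2\le\omega,
\end{equation}
where $\gamma$ depends on $i$. Replace the signs outside $I$ by Gaussian variables, at a cost of at most $\rho(\lfloor4n/5\rfloor)$. To replace the remaining signs, apply Lemma \ref{lem:interp} to $(x_i)_{i\in I}$, with $G_0=\sum_{j\notin I}g_jx_j$. By Step 3,
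$$
E\|\bar a(t)\|\le\sqrt{7n}\,\chi(t)\,\omega\le C\sqrt p\,\chi(t)\sqrt\omega.
$$
The choice $u=(\chi(t)\sqrt\omega)^{12/5}$ gives
$$
\W(Z_0,Z_\infty)\le C\sqrt p\,\omega^{3/10}\int_0^\infty r(t)^{-1/2}\chi(t)^{3/5}\,dt\le C\sqrt p\,\omega^{3/10}.
$$
Thus $\rho(n)\le\rho(\lfloor4n/5\rfloor)+C\sqrt p\,(p/n)^{3/10}$. We iterate until the number of vectors falls below $8p$. The error terms are dominated by a geometric series with sum $C\sqrt p$.

\noindent{\bf Step 2} (Choice of $I$). For a set $J$ of $\lceil n/2\rceil$ indices and $i\notin J$, let $\Pi$ be the orthogonal projection onto the column space of the matrix with rows $x_j'$, $j\in J\cup\{i\}$. Put $h(i,J)=\Pi_{ii}$. Since $\tr\Pi\le p$, the average of $h(i,J)$ over all pairs is at most $2p/n$. So there is a $J$ such that $h(i,J)\le4p/n\le1/2$ for at least half of the $i\notin J$. Let $I$ be the set of these $i$. It has at least $\lfloor n/2\rfloor/2\ge n/5$ elements. For $i\in I$ and $h=h(i,J)$, we have $(1-h)x_i=\sum_{j\in J}\Pi_{ij}x_j$ and $\sum_{j\in J}\Pi_{ij}^2=h(1-h)$. This gives \eqref{eq:rep} with $\|\gamma\|^2=h/(1-h)\le\omega$.

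\noindent{\bf Step 3} (Bound on $\bar a$). We show that $E[\bar a_i(t)^2]\le7\chi(t)^2\omega^2$ for $i\in I$. Write $\xi=\xi_i(t)$, $a=a_i(t)$ and $\theta=\|\gamma\|\le1$. If $\theta=0$, then $x_i=0$ and $\bar a_i(t)=0$. Otherwise, by \eqref{eq:rep},
$$
V_t=\sum_{j\notin I}(g_j+\xi\gamma_j)x_j+\sum_{j\in I\setminus\{i\}}\xi_j(t)x_j.
$$
Put $\zeta=\sum_{j\notin I}g_j\gamma_j/\theta\sim N(0,1)$. Then $V_t$ is a function of $\zeta+\theta\xi$ and of variables independent of $(\xi,\zeta)$. By Jensen's inequality, it suffices to bound the second moment of $E[a\mid\zeta+\theta\xi]$.

Let $\Lambda(x,y)=e^{-\theta^2x^2/2}\cosh(\theta xy)$, and let $\varphi$ be the standard normal density. The variable $\xi$ is symmetric and $a$ is an even function of $\xi$, so this second moment equals
$$
\int\frac{\big(E[a\Lambda(\xi,y)]\big)^2}{E[\Lambda(\xi,y)]}\,\varphi(y)\,dy.
$$
The denominator is at least $e^{-1/2}$. In the numerator we may replace $\Lambda$ by $\Lambda-1$, because $E[a]=0$. For $|x|\le1$,
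$$
\int(\Lambda(x,y)-1)^2\varphi(y)\,dy=\cosh(\theta^2x^2)-1\le\theta^4.
$$
By Minkowski's inequality and $E|a|\le2\chi(t)$, the second moment is at most $4e^{1/2}\chi(t)^2\theta^4\le7\chi(t)^2\omega^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:reduce}, it suffices to show that $\kappa\le C$. Let $n\le8p$ and $x_1,\dots,x_n\in[-1,1]^p$. Consider the interpolation with $G_0=0$, and fix $t_0>0$. We pass from $Z_0=G_x$ to $Z_\infty$ in three steps.

First, Lemma \ref{lem:interp} with $u=\min\{1,n/p\}^2$ gives
$$
\W(Z_0,Z_{t_0})\le Ct_0\,r(t_0)^{-1/2}\psi(n).
$$

Second, let $Y_i=(1-\xi_i(t_0)^2)^{1/2}x_i$ and $Z^\circ=V_{t_0}+\sum_ig_iY_i$. Since $\sum_iE[Y_iY_i']=r(t_0)\Sigma_x$, Theorem \ref{thm:gauss} and \eqref{eq:cond} give $\W(Z_{t_0},Z^\circ)\le C\psi(n)$.

Third, condition on the paths up to time $t_0$. Then $Z_\infty-V_{t_0}=\sum_i(\xi_i(\infty)-\xi_i(t_0))x_i$ is a sum of independent centered vectors of sup norm at most $2$, and its covariance is $\sum_iY_iY_i'$. Only the $n_0$ indices with $|\xi_i(t_0)|<1$ contribute, and $E[n_0]=\chi(t_0)n$. Lemma \ref{lem:reduce}, \eqref{eq:cond} and the concavity of $\psi$ give
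$$
\W(Z^\circ,Z_\infty)\le C(1+\kappa)E[\psi(n_0)]\le C(1+\kappa)\psi(\chi(t_0)n).
$$

Since $p/n\ge1/8$, \eqref{eq:psi} shows that an absolute constant $t_0$ makes the last expression at most $(1+\kappa)\psi(n)/2$. Therefore $\rho(n)\le(C+\kappa/2)\psi(n)$ for $n\le8p$. By Lemma \ref{lem:long}, the same inequality holds for $n>8p$, with a larger $C$. Thus $\kappa\le C+\kappa/2$. As $\kappa$ is finite, $\kappa\le2C$. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
We may take $b=1$. Let $m\le p$ be a power of two, and let $A$ be an $m\times m$ Hadamard matrix, so that its entries are $\pm1$ and $A'A=mI_m$. With probability $v/n$, let $X_i$ be a uniformly chosen column of $A$ multiplied by a uniform sign, and otherwise let $X_i=0$. The other $p-m$ coordinates are set to zero and ignored. Then $S=A\zeta$, where $\zeta\in\mathbb Z^m$ and $E\|\zeta\|_1\le v$. Also, $G=A\gamma$ with $\gamma\sim N(0,(v/m)I_m)$. Let $M\ge e$ be an absolute constant, to be chosen in Case 2.

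\noindent{\bf Case 1} ($p\le Mv$). We combine the lattice argument of \cite{Zhai} with the Hadamard example from discrepancy theory. Let $m$ be the largest power of two not exceeding $\min\{p,v\}$, so that $m\ge p/(2M)$. Each $\gamma_k$ has a unimodal density bounded by one, so its fractional part has density at most $2$. Hence $\gamma_k$ is within $1/16$ of an integer with probability at most $1/4$. By Markov's inequality, with probability at least $1/2$ this happens for at most half of the $k$. On that event,
$$
\|S-G\|_\infty\ge m^{-1/2}\|A(\zeta-\gamma)\|=\|\zeta-\gamma\|\ge\frac{\sqrt{m/2}}{16}\ge\frac{\psi(v)}{32\sqrt M}.
$$

\noindent{\bf Case 2} ($p>Mv$). Take $m>p/2$. With probability at least $3/4$, $\|\zeta\|_1\le k:=\lfloor4v\rfloor$. On that event $S$ lies in a fixed set of at most $\binom{2m+k}k\le\exp(Cv\log(p/v))$ points. The coordinates of $G$ are independent $N(0,v)$ variables. Hence, for every fixed $z$ and $t^2=\frac12\log(p/v)$,
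$$
P\big(\|G-z\|_\infty\le t\sqrt v\big)\le\big(1-P(|g_1|>t)\big)^m\le\exp\big(-cpe^{-t^2}\big)=\exp\big(-cv\sqrt{p/v}\big).
$$
Since $v\ge1$, a union bound shows that for large $M$ the vector $G$ is within $t\sqrt v$ of the fixed set with probability at most $1/4$. Finally, $t\sqrt v\ge c\psi(v)$. \qed

\subsection{Proof of Corollary \ref{cor:rates}}
The lower bounds follow from Theorem \ref{thm:lower} with $v=\min\{n,p\}$ and $b=(n/v)^{1/q}$. The upper bound for $q=\infty$ is \eqref{eq:intro}. For $q<\infty$, Markov's inequality gives $\nu_X(t)\le n\min\{1,t^{-q}\}$. With the same $v$ and $b$, we have $\psi(n)\le C\psi(v)$, and therefore
$$
\II(X)\le b\psi(n)+b\int_1^\infty\psi(vy^{-q})\,dy\le Cb\psi(v)\Big(1+\int_1^\infty y^{-q/2}\sqrt{1+q\log y}\,dy\Big).
$$
The second inequality uses \eqref{eq:psi} and $v\le p$. The last integral is finite for $q>2$, and $b\psi(v)/\sqrt n$ has the stated order. \qed

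\section{Proofs for Section \ref{sec:boot}}\label{app:boot}

\subsection{Proof of Theorem \ref{thm:gauss}}
{\bf Step 1} (Reduction). It suffices to prove that
\begin{equation}\label{eq:gaussb}
E\Big[\W\big(N(0,\hat\Omega),N(0,\Omega)\big)\Big]\le C\psi(v)\quad\text{when }\max_i\|Y_i\|_\infty\le1,
\end{equation}
where $v=\sum_iP(Y_i\ne0)>0$. Indeed, in general $\hat\Omega$ and $\Omega$ are the sums over $j\in\mathbb Z$ of the corresponding matrices for the vectors $Y_i1\{2^{j-1}<\|Y_i\|_\infty\le2^j\}$. The theorem then follows from \eqref{eq:gaussb}, subadditivity under convolution, and \eqref{eq:slice}.

To prove \eqref{eq:gaussb}, let $K_0=K(u)$ with $u=\min\{1,v/p\}^2$, and define
$$
\mathcal S(H,\Gamma)=\sum_{K<K_0}\beta_Ks_K(H,\Gamma)+1\{K_0<p\}\sqrt v\,s_{K_0}(H,\Gamma).
$$

\noindent{\bf Step 2} (Symmetrization). Let $(\tilde Y_i)$ be an independent copy of $(Y_i)$, and put $\tilde\Omega=\sum_i\tilde Y_i\tilde Y_i'$ and
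$$
\Theta=\sup_H\frac{|\langle\hat\Omega-\tilde\Omega,H\rangle|}{\mathcal S(H,\hat\Omega+\tilde\Omega)}.
$$
The supremum is over symmetric matrices, and by continuity it can be restricted to rational ones. Exchanging $Y_i$ and $\tilde Y_i$ at random does not change the denominator. So the law of $\Theta$ is unchanged if $\hat\Omega-\tilde\Omega$ is replaced by $\sum_i\epsilon_i(Y_iY_i'-\tilde Y_i\tilde Y_i')$.

Condition on $(Y,\tilde Y)$ and apply Lemma \ref{lem:max} to the $N$ nonzero vectors among them. The vector of coefficients is a sum of two vectors, one for $Y$ and one for $\tilde Y$, and part (i) applies to each. Hence the conditional second moment of the symmetrized supremum is at most $C(1+N/v)$. Since $E[N]=2v$, we get $E[\Theta^2]\le C$.

Put $\bar\Theta=(E[\Theta^2\mid Y])^{1/2}$. Integrate over $\tilde Y$, apply the Cauchy--Schwarz inequality to each term of $\mathcal S$, and use the concavity of $s_K^2$ in its second argument. This gives, almost surely and for all symmetric $H$,
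\begin{equation}\label{eq:sym}
|\langle\hat\Omega-\Omega,H\rangle|\le E\big[\Theta\,\mathcal S(H,\hat\Omega+\tilde\Omega)\mid Y\big]\le\bar\Theta\,\mathcal S(H,\hat\Omega+\Omega).
\end{equation}

\noindent{\bf Step 3} (Interpolation). Fix $Y$ and $F\in\LL$, and let $G_t\sim N(0,\Omega_t)$ with $\Omega_t=t\hat\Omega+(1-t)\Omega$. Then
$$
\frac d{dt}E[F(G_t)]=\frac12\big\langle\hat\Omega-\Omega,E[\nabla^2F(G_t)]\big\rangle,\qquad0<t<1.
$$
The matrix $\Omega_t-\min\{t,1-t\}(\hat\Omega+\Omega)$ is positive semidefinite. So Lemma \ref{lem:hess} and \eqref{eq:Ku} give $E[\nabla^2F(G_t)]=E[H]$, where
$$
E[\mathcal S(H,\hat\Omega+\Omega)]\le C\,\frac{\sqrt p\,u^{1/4}+1\{v<p\}\sqrt{v\log(e/u)}}{\sqrt{\min\{t,1-t\}}}\le\frac{C\psi(v)}{\sqrt{\min\{t,1-t\}}}.
$$
Combining this with \eqref{eq:sym} and integrating over $t$ gives $|E[F(G_1)]-E[F(G_0)]|\le C\bar\Theta\psi(v)$. The bound does not depend on $F$, and $E[\bar\Theta]\le C$. This proves \eqref{eq:gaussb}. \qed

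\subsection{Proof of Theorem \ref{thm:boot}}
Let $\hat\Sigma=\sum_iX_iX_i'$ and $\check\Sigma=\sum_i(X_i-\bar X)(X_i-\bar X)'$. For Gaussian multipliers, the conditional law of $S^*$ is $N(0,\check\Sigma)$. For the other two methods it is within $Cb\psi(n)$ of $N(0,\check\Sigma)$, by Theorem \ref{thm:main} applied conditionally on the data.

Comparing $\sum_ig_i(X_i-\bar X)$ with $\sum_ig_iX_i$ gives $\W(N(0,\check\Sigma),N(0,\hat\Sigma))\le\sqrt n\|\bar X\|_\infty$. By the maximal inequality for sub-Gaussian variables, the mean of this bound is at most $b\sqrt{2\log(2p)}\le Cb\psi(1)\le Cb\psi(n)$. Theorem \ref{thm:gauss} takes us from $N(0,\hat\Sigma)$ to $N(0,\Sigma)$, and Theorem \ref{thm:main} from $N(0,\Sigma)$ to the law of $S$, each at an expected cost of at most $Cb\psi(n)$. It remains to divide by $\sqrt n$. \qed

\section{A Lemma on Hessians of Lipschitz Functions}\label{app:hess}

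\begin{proof}[Proof of Lemma \ref{lem:hess}]
Let $B_t$ be $\Omega^{1/2}$ times a standard Brownian motion in $\RR^p$, and let $(\mathcal F_t)$ be the filtration of the latter. Put $H(t)=E[\nabla^2F(B_1)\mid\mathcal F_t]$. We take $H=H(U)$, where $U$ is uniform on $[0,1]$ and independent of the Brownian motion. Clearly $E[H]=E[\nabla^2F(G)]$.

By It\^o's formula, the martingale $f_k(t)=E[\partial_kF(B_1)\mid\mathcal F_t]$ has quadratic variation $\eta_k(t)^2dt$, where $\eta_k(t)^2=H_k(t)'\Omega H_k(t)$. Write $f_k=\pi_k^+-\pi_k^-$, with
$$
\pi_k^\pm(t)=\frac1{2p}+E\big[\max\{\pm\partial_kF(B_1),0\}\mid\mathcal F_t\big].
$$
These $2p$ martingales are at least $1/(2p)$, and their sum is at most $2$ because $\|\nabla F\|_1\le1$. Denote their quadratic variations by $\eta_k^\pm(t)^2dt$, so that $\eta_k^2\le2(\eta_k^+)^2+2(\eta_k^-)^2$.

Fix $K$ and let $w(x)=x(1+Kx)$. The weights $\pi_k=(\pi_k^++\pi_k^-)/2$ are admissible in \eqref{eq:sK}, and $w(\pi_k)\ge w(\pi_k^\pm)/4$. Therefore
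\begin{equation}\label{eq:sKt}
s_K^2(H(t),\Omega)\le8\sum_{k,\pm}\frac{\eta_k^\pm(t)^2}{w(\pi_k^\pm(t))}.
\end{equation}
The function
$$
\Phi(x)=x\log\Big(1+\frac1{Kx}\Big)+\frac1K\log(1+Kx)
$$
is nonnegative and increasing, and its second derivative is $-1/w$. It\^o's formula and then Jensen's inequality give
$$
E\Big[\int_0^1\sum_{k,\pm}\frac{\eta_k^\pm(t)^2}{w(\pi_k^\pm(t))}\,dt\Big]\le2\sum_{k,\pm}\Phi(\pi_k^\pm(0))\le4p\,\Phi(1/p)\le4\big(\log(1+p/K)+1\big)\le8L_K.
$$
Together with \eqref{eq:sKt}, this proves the lemma.
\end{proof}

\section{Technical Lemmas on Quadratic Forms}\label{app:max}

\subsection{Preliminaries}
We use two standard inequalities. The first is Rosenthal's inequality in Euclidean space (see Pinelis \cite{Pinelis}). For independent centered random vectors $\zeta_k$ of any dimension,
\begin{equation}\label{eq:ros}
E\Big\|\sum_k\zeta_k\Big\|^8\le C\Big(\sum_kE\|\zeta_k\|^2\Big)^4+C\sum_kE\|\zeta_k\|^8.
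\end{equation}
The second is concentration for convex Lipschitz functions (Boucheron, Lugosi and Massart \cite{BLM}, Theorem 6.10). If $a$ has independent coordinates in $[-1,1]$, all points of $\mathcal D\subset\RR^N$ have norm at most $\sigma$, and $Z=\sup_{\delta\in\mathcal D}|a'\delta|$, then
\begin{equation}\label{eq:conc}
P\big(Z>E[Z]+t\big)\le e^{-t^2/(8\sigma^2)},\qquad t>0.
\end{equation}

The next lemma represents vectors, approximately, as combinations of one another with small coefficients.

\begin{lemma}[Choice of Weights]\label{lem:weights}
Let $z_1,\dots,z_N\in\RR^p$ satisfy $|z_{ik}|\le\mu_k$ for all $i$ and $k$, and let $\ell_1,\dots,\ell_N\ge0$. There are $\lambda_i\in[0,\ell_i]$ with $\sum_i\lambda_i\le(\sum_k\mu_k)^2$ and the following property. For each $i$ with $\lambda_i<\ell_i$, there are $y_i\in\RR^p$ and $\tau_i\in\RR^N$ such that
\begin{equation}\label{eq:weights}
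z_i=y_i+\sum_j\tau_{ij}z_j,\qquad\|\tau_i\|^2\le\lambda_i,\qquad\|y_i\|^2+\sum_j\frac{\tau_{ij}^2}{\lambda_j}\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $t$ increase from zero, and define the $\lambda_i$ together with the matrices
$$
M(t)=I_p+\sum_j\min\{t,\lambda_j\}z_jz_j'
$$
by letting $\lambda_i$ be the first $t\ge0$ at which $z_i'M(t)^{-1}z_i\le1$ or $t=\ell_i$. This is well defined, since $M(t)$ involves only those $\lambda_j$ that are already determined at time $t$. Except at finitely many $t$,
$$
\frac d{dt}\log\det M(t)=\sum_{i\colon\lambda_i>t}z_i'M(t)^{-1}z_i\ge\#\{i\colon\lambda_i>t\}.
$$
Put $\Lambda=\sum_i\lambda_i$. Integration, Hadamard's inequality and the bound $\log(1+y^2)\le y$ for $y\ge0$ give
$$
\Lambda\le\log\det M(\infty)\le\sum_k\log(1+\Lambda\mu_k^2)\le\sqrt\Lambda\sum_k\mu_k,
$$
which is the claimed bound on $\Lambda$.

If $\lambda_i<\ell_i$, set $y_i=M(\lambda_i)^{-1}z_i$ and $\tau_{ij}=\min\{\lambda_i,\lambda_j\}z_j'y_i$. The identity in \eqref{eq:weights} is $z_i=M(\lambda_i)y_i$. Both inequalities follow from
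\[
\|y_i\|^2+\sum_j\min\{\lambda_i,\lambda_j\}(z_j'y_i)^2=z_i'M(\lambda_i)^{-1}z_i\le1.\qedhere
\]
\end{proof}

\subsection{Approximation at a Single Scale}
Fix $x_1,\dots,x_N\in[-1,1]^p$. Let $\bX$ be the $N\times p$ matrix with rows $x_i'$ and columns $c_1,\dots,c_p$. For a symmetric $H$, put
$$
Q=Q(H)=\bX H\bX'=\sum_{k=1}^pc_kh_k',\qquad h_k=\bX H_k.
$$
Then $Q_{ii}=x_i'Hx_i$ and $\|h_k\|^2=H_k'\Sigma_xH_k$. In particular, $Q=0$ if $s_K(H,\Sigma_x)=0$. For $J\subset\{1,\dots,N\}$, let $P_J$ be the projection onto the coordinates in $J$.

\begin{lemma}[Approximation by a Finite Family]\label{lem:approx}
For each $K\in\KK$ there is a family $\mathcal T_K$ of at most $\exp(CKL_K)$ triples $(T,A,J)$. Here $T$ is an $N\times N$ matrix with $\|T\|_F^2\le CK$, $A$ is an $N\times(p+N)$ matrix whose rows have norm at most one, and $J\subset\{1,\dots,N\}$. For every symmetric $H$, with $s=s_K(H,\Sigma_x)$, there are a triple in $\mathcal T_K$, vectors $d_1,\dots,d_p\in\RR^N$ and a matrix $B$ such that
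\begin{equation}\label{eq:R}
R:=(I_N-T)Q(H)=P_J\sum_kc_kd_k'+AB
\end{equation}
and
\begin{equation}\label{eq:Rb}
\sum_k\|d_k\|\le Cs,\quad\max_k\|d_k\|\le\frac{Cs}K,\quad\|B\|_F\le C\Big(\frac pK\Big)^{1/8}s,\quad\|\diag(R)\|_1\le C\sqrt Ns.
\end{equation}
Moreover, $T=0$ if $K=1$, and $R=0$ if $K=p$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the column space of $\bX$. Put $\ell_i=\Pi_{ii}$, so that $\sum_i\ell_i\le p$ and $\Pi Q=Q$. For $K=p$ we use the single triple $(\Pi,0,\emptyset)$, with $d_k=0$ and $B=0$.

For $K<p$ we may assume that $s>0$. Let $\pi$ attain the minimum in \eqref{eq:sK}, and write $\eta_k=\|h_k\|$. For $K=1$, the Cauchy--Schwarz inequality gives $\sum_k\eta_k\le\sqrt2s$, and we take $T=0$, $A=0$, $J=\{1,\dots,N\}$, $d_k=h_k$ and $B=0$. Now let $1<K<p$.

\noindent{\bf Step 1} (Sampling the columns). Call $k$ heavy if $K\pi_k\ge1$, and light otherwise. By \eqref{eq:sK} and the Cauchy--Schwarz inequality,
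\begin{equation}\label{eq:hl}
\sum_{k\text{ heavy}}\frac{\eta_k^2}{K\pi_k^2}\le2s^2,\qquad K\sum_{k\text{ light}}\eta_k^2\le\sum_{k\text{ light}}\frac{\eta_k^2}{\pi_k}\le2s^2,\qquad\sum_{k\text{ light}}\eta_k\le\sqrt2s.
\end{equation}
For heavy $k$, set $m_k=\lceil K\pi_k\rceil$ and $\tilde h_k=h_k$. For light $k$, let the $m_k$ be independent Bernoulli variables with means $\alpha_k=\min\{1,K\eta_k/s\}$, and set $\tilde h_k=m_kh_k/\alpha_k$. Define
$$
\bar h_k=\sqrt K\,\tilde h_k/m_k,\qquad d_k=h_k-\tilde h_k,\qquad D=\sum_kc_kd_k',
$$
with $\bar h_k=0$ when $m_k=0$. The rows of $D$ are the transposes of the vectors $D_j=\sum_kx_{jk}d_k$.

The $d_k$ are independent and centered, and they vanish unless $k$ is light and $0<\alpha_k<1$. They satisfy $\|d_k\|\le s/K$, $E\|d_k\|\le2\eta_k$ and $E\|d_k\|^2\le s\eta_k/K$. For light $k$, we also have $E\|\bar h_k\|^2=K\eta_k^2/\alpha_k\le K\eta_k^2+s\eta_k$. By \eqref{eq:hl} and \eqref{eq:ros}, each of the following five bounds therefore holds for the expectation of its left side:
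\begin{equation}\label{eq:five}
\begin{gathered}
\sum_km_k\le CK,\qquad\sum_k\|\bar h_k\|^2\le Cs^2,\qquad\sum_k\|d_k\|\le Cs,\\
\|D\|_F^2\le\frac{CNs^2}K,\qquad\sum_j\ell_j\|D_j\|^8\le Cp\Big(\frac{s^2}K\Big)^4.
\end{gathered}
\end{equation}
By Markov's inequality, some realization satisfies all five, with the constants multiplied by six. We fix it.

\noindent{\bf Step 2} (The triple). Apply Lemma \ref{lem:weights} with $z_{ik}=m_kx_{ik}/\sqrt K$, $\mu_k=m_k/\sqrt K$ and the numbers $\ell_i$ above. By \eqref{eq:five}, $\sum_i\lambda_i\le CK$. Let $J=\{i\colon\lambda_i<\ell_i\}$. For $i\in J$, let the $i$th rows of $T$ and $A$ be
$$
\tau_i'\qquad\text{and}\qquad\Big(y_i',\ -\frac{\tau_{i1}}{\sqrt{\lambda_1}},\dots,-\frac{\tau_{iN}}{\sqrt{\lambda_N}}\Big).
$$
For $i\notin J$, let them be $e_i'\Pi$ and $0$. In both cases the row of $T$ has squared norm at most $\lambda_i$, and the row of $A$ has norm at most one. So $\|T\|_F^2\le CK$.

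The triple depends on $H$ only through $(m_1,\dots,m_p)$. There are at most $\exp(CKL_K)$ vectors of $p$ nonnegative integers with sum at most $CK$, and we let $\mathcal T_K$ consist of the corresponding triples.

\noindent{\bf Step 3} (The remainder). For $i\notin J$, the $i$th row of $R$ is zero because $\Pi Q=Q$. The $i$th row of $Q-D$ is $\sum_kz_{ik}\bar h_k'$ for every $i$. Hence, by \eqref{eq:weights}, the $i$th row of $R$ for $i\in J$ is
\begin{equation}\label{eq:row}
D_i'+\sum_ky_{ik}\bar h_k'-\sum_j\tau_{ij}D_j'.
\end{equation}
This is \eqref{eq:R}, where $B$ has rows $\bar h_1',\dots,\bar h_p',\sqrt{\lambda_1}D_1',\dots,\sqrt{\lambda_N}D_N'$. By H\"older's inequality, $\lambda_j\le\ell_j$ and \eqref{eq:five},
$$
\|B\|_F^2\le Cs^2+\Big(\sum_j\lambda_j\Big)^{3/4}\Big(\sum_j\ell_j\|D_j\|^8\Big)^{1/4}\le C\Big(\frac pK\Big)^{1/4}s^2.
$$
Finally, applying the Cauchy--Schwarz inequality to each of the three terms in \eqref{eq:row} gives
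\[
\|\diag(R)\|_1\le\sqrt N\sum_k\|d_k\|+\sqrt N\Big(\sum_k\|\bar h_k\|^2\Big)^{1/2}+\|T\|_F\|D\|_F\le C\sqrt Ns.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:max}}
{\bf Step 1} (Main argument). For every $H$ and $K$, fix a triple and a remainder $R_K=R_K(H)$ as in Lemma \ref{lem:approx}. Since $\|c_k\|_\infty\le1$ and the rows of $A$ have norm at most one,
\begin{equation}\label{eq:radius}
\|\diag(R_K)\|\le\sum_k\|d_k\|+\|B\|_F\le C(p/K)^{1/8}s_K.
\end{equation}
For $K<p$, put $\delta_K(H)=\diag(R_K)-\diag(R_{2K})$. As $R_1=Q(H)$,
\begin{equation}\label{eq:chain}
\sum_ia_ix_i'Hx_i=\sum_{K<K_0}a'\delta_K(H)+a'\diag(R_{K_0}).
\end{equation}
Define the seminorms
$$
\Xi_K(a)=\sup_H\frac{|a'\delta_K(H)|}{s_K(H,\Sigma_x)},\qquad\Xi(a)=\max_{K<p}\frac{\Xi_K(a)}{\beta_K}.
$$
Part (ii) follows from \eqref{eq:chain}, \eqref{eq:radius}, the last bound in \eqref{eq:Rb}, and $R_p=0$. For $a$ as in part (i), Steps 2 and 3 show that
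\begin{equation}\label{eq:XiK}
E[\Xi_K(a)^2]\le C(p/K)^{1/4}KL_K.
\end{equation}
Hence $E[\Xi(a)^2]\le C\sum_K(K/p)^{1/12}L_K\le C$, which is part (i).

\noindent{\bf Step 2} (A fixed pair of triples). Fix $(T,A,J)\in\mathcal T_K$ and $(\tilde T,\tilde A,\tilde J)\in\mathcal T_{2K}$. Let $\mathcal D$ be the set of vectors $\delta_K(H)/((p/K)^{1/8}s_K)$, where $H$ ranges over the matrices with $s_K>0$ to which these two triples were assigned. Since $s_{2K}\le s_K$, \eqref{eq:radius} shows that all points of $\mathcal D$ have norm at most $C$. We claim that
\begin{equation}\label{eq:width}
E\Big[\sup_{\delta\in\mathcal D}|a'\delta|\Big]\le C\sqrt K.
\end{equation}

Because $Q$ is symmetric, the matrices $(I_N-T)Q(I_N-\tilde T)'$ and $(I_N-\tilde T)Q(I_N-T)'$ are transposes of each other. Equating their diagonals gives
\begin{equation}\label{eq:link}
\delta_K(H)=\diag(R_K\tilde T')-\diag(R_{2K}T').
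\end{equation}
Let $\tilde\tau_i'$ and $A_i'$ be the rows of $\tilde T$ and $A$. By \eqref{eq:R},
$$
a'\diag(R_K\tilde T')=\sum_kd_k'U_k+\langle B,V\rangle,\qquad U_k=\sum_{i\in J}a_ix_{ik}\tilde\tau_i,\qquad V=\sum_ia_iA_i\tilde\tau_i'.
$$
Neither $U_k$ nor $V$ depends on $H$. Since $\|\tilde T\|_F^2\le CK$, we have $E\|V\|_F^2\le CK$, and $E\|U_k\|^8\le CK^4$ by \eqref{eq:ros}. The first two bounds in \eqref{eq:Rb} imply $(\sum_k\|d_k\|^{8/7})^{7/8}\le Cs_KK^{-1/8}$. H\"older's inequality therefore gives
$$
\frac{|a'\diag(R_K\tilde T')|}{(p/K)^{1/8}s_K}\le C\Big(\frac1p\sum_k\|U_k\|^8\Big)^{1/8}+C\|V\|_F,
$$
and the right side has mean at most $C\sqrt K$. The second term in \eqref{eq:link} is bounded in the same way, with the two triples exchanged. This proves \eqref{eq:width}.

\noindent{\bf Step 3} (Union bound). There are at most $\exp(CKL_K)$ pairs of triples. By \eqref{eq:width} and \eqref{eq:conc},
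$$
P\Big((p/K)^{-1/8}\,\Xi_K(a)>C\sqrt K+t\Big)\le\exp\big(CKL_K-ct^2\big),\qquad t>0.
$$
Integrating this bound gives \eqref{eq:XiK}. \qed

\begin{thebibliography}{99}

\bibitem{Bansal} N. Bansal. Constructive algorithms for discrepancy minimization. In \emph{Proceedings of FOCS}, 2010.

\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{CMU25} M. D. Cattaneo, R. P. Masini, and W. G. Underwood. Yurinskii's coupling for martingales. \emph{Annals of Statistics}, 53, 2025.

\bibitem{CMU26} M. D. Cattaneo, R. P. Masini, and W. G. Underwood. Higher-order Yurinskii coupling. arXiv:2611.41795, 2026.

\bibitem{CCK} V. Chernozhukov, D. Chetverikov, and K. Kato. Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \emph{Annals of Statistics}, 41, 2013.

\bibitem{CCKK} V. Chernozhukov, D. Chetverikov, K. Kato, and Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474, 2026.

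\bibitem{Cohen} M. B. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng, and A. Sidford. Uniform sampling for matrix approximation. In \emph{Proceedings of ITCS}, 2015.

\bibitem{DP} R. M. Dudley and W. Philipp. Invariance principles for sums of Banach space valued random elements and empirical processes. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 62, 1983.

\bibitem{EMZ} R. Eldan, D. Mikulincer, and A. Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Annals of Probability}, 48, 2020.

\bibitem{FSWW} X. Fang, Z.-Y. Su, J. Wang, and X. Wang. Sharp fourth-moment Wasserstein CLT bounds. arXiv:2610.35354, 2026.

\bibitem{Gluskin} E. D. Gluskin. Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces. \emph{Mathematics of the USSR-Sbornik}, 64, 1989.

\bibitem{LW} T. L. Lai and C. Z. Wei. Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems. \emph{Annals of Statistics}, 10, 1982.

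\bibitem{LM} S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM Journal on Computing}, 44, 2015.

\bibitem{PV} L. Pesenti and A. Vladu. Discrepancy minimization via regularization. In \emph{Proceedings of SODA}, 2023.

\bibitem{Pinelis} I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. \emph{Annals of Probability}, 22, 1994.

\bibitem{Pisier} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem{Pollard} D. Pollard. \emph{A User's Guide to Measure Theoretic Probability}. Cambridge University Press, 2002.

\bibitem{Ruan} Y. Ruan. Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258, 2026.

\bibitem{Spencer} J. Spencer. Six standard deviations suffice. \emph{Transactions of the American Mathematical Society}, 289, 1985.

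\bibitem{Villani} C. Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\bibitem{Y} V. V. Yurinskii. On the error of the Gaussian approximation for convolutions. \emph{Theory of Probability and Its Applications}, 22, 1977.

\bibitem{Zhai} A. Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probability Theory and Related Fields}, 170, 2018.

\end{thebibliography}

\end{document}
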